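\documentclass{amsart}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\set}[1]{\mathbf{1}_{#1}}
\newcommand{\abs}[1]{\vert #1\vert}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Finitely Additive Measure Rigidity]{Finitely Additive Measure Rigidity on the Torus and in the Affine Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Invariant finitely additive measures on Borel sets are studied through the
Dol\'eans-Dade measure of an auxiliary increasing process. We prove that any
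such measure on the $d$-torus, $d\geq2$, which is invariant under $\SL_d(\Z)$,
or under a finitely generated, strongly irreducible and proximal subgroup, is a
multiple of Lebesgue measure off the rational points. As an application we
solve the Borel Ruziewicz problem for von Neumann's group of area preserving
affine maps of the plane, and show that two bounded Borel sets with non empty
interior and equal area are equidecomposable under this group with Borel pieces.
\end{abstract}

\maketitle

\section{Introduction}

Invariance under a large group may force a finitely additive measure to be
countably additive. Whether this happens for Lebesgue measure is the problem of
Ruziewicz. For isometries the answer is negative on the circle, the line and
the plane, by Banach \cite{banach}, and positive in higher dimension, by
Margulis \cite{margulis80}, \cite{margulis82}, Sullivan \cite{sullivan} and
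Drinfeld \cite{drinfeld}. Two classical actions which are far from isometric
behave like the latter. One is the action of $\SL_d(\Z)$ on $\T^d=\R^d/\Z^d$:
answering a question of Rosenblatt, Dani \cite{dani} proved uniqueness among
the measures that vanish on the set of rational points. The other is the action
of $\SL_2(\Z)\ltimes\R^2$ on the plane, with which von Neumann \cite{neumann}
obtained his version of the Banach Tarski paradox.

All these theorems concern measures defined on the Lebesgue measurable sets.
Every subset of a null set is then in the domain, and null sets are disposed of
by paradoxical decompositions with arbitrary pieces. On Borel sets this step is
not available; indeed a paradoxical action may preserve a finitely additive
Borel probability and no countably additive one \cite{cjmst}. The resulting
question is known as the Borel Ruziewicz problem, see \cite{wagon}. For the
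sphere it has just been solved by Slutsky \cite{slutsky}. For von Neumann's
action it is stated as open by Grabowski, M\'ath\'e and Pikhurko
\cite[Section 1.5]{gmp}, who prove uniqueness on the larger class of measurable
sets with the property of Baire. In this paper we settle the Borel problem for
the torus (Theorem \ref{theorem torus}) and for von Neumann's action (Theorem
\ref{theorem plane}), and we deduce a Borel equidecomposition theorem in the
plane (Theorem \ref{theorem equidecomposition}).

Our plan resembles that of Cassese \cite{cassese}, whose first step we follow. There a finitely additive
measure is split into its countably and purely finitely additive parts, these
are studied by means of a finitely additive Dol\'eans-Dade measure on the
product of the sample space with time, and a true probability is obtained as a
conclusion. Our problem comes with no time parameter, so we create one: we fill
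a set carrying the purely finitely additive part by a continuous increasing
process, in such a way that each point is filled before most of its neighbours.
Invariance and integration by parts show that this can happen only if that part
is zero.

Throughout, $X$ is a compact metric space, $\B$ its Borel $\sigma$ algebra and
$\Gamma$ a group of bi-Lipschitz homeomorphisms of $X$. We write $ba(\B)_+$ for
the finitely additive functions $m:\B\to\R_+$ and $m(f)$ for the integral of a
bounded Borel function. We say that $m$ is invariant if $m(gB)=m(B)$ for
$g\in\Gamma$ and $B\in\B$, and that it is carried by $E\in\B$ if
$m(X\setminus E)=0$. A \textit{step law} is a finitely supported probability
$\nu$ on $\Gamma$ with $\nu(g)=\nu(g^{-1})$. It defines the operator
\begin{equation}
T_\nu f(x)=\sum_g\nu(g)f(gx)
\end{equation}
The convolution power $\nu^{*\ell}$ is again a step law, with operator
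$T_\nu^\ell$. For a Lipschitz function we put $\norm{f}=\sup\abs{f}+\Lip f$.

The decomposition of Yosida and Hewitt \cite{yosida} is needed in the following
form.

\begin{lemma}
\label{lemma YH}
An invariant $m\in ba(\B)_+$ is the sum of two invariant elements $m^c$ and
$m^\perp$ of $ba(\B)_+$, where $m^c$ is countably additive and $m^\perp$ has
this property: for each countably additive probability $\mu$ on $\B$ and each
$\eta>0$ it is carried by a set $Y\in\B$ with $\mu(Y)<\eta$.
\end{lemma}

\begin{proof}
The countably and purely finitely additive parts of $m$ are unique, hence
invariant. Since $m^\perp\wedge\mu=0$, there are $Y_k\in\B$ with
$\mu(Y_k)+m^\perp(X\setminus Y_k)<2^{-k}\eta$. Take $Y=\bigcup_{k\geq1}Y_k$.
\end{proof}

\section{Invariance and the Dol\'eans-Dade Measure}
\label{sec Doleans}

By an \textit{increasing process} we mean a family $w=(w_t:t\in\R_+)$ of Borel
functions from $X$ to $[0,1]$ such that $w_0=0$ and every path
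$t\mapsto w_t(x)$ is non decreasing. A set $E\in\B$ will be called
\textit{exhaustible} if there are a step law $\nu$ and an increasing process
$w$ such that
\begin{enumerate}
\item[(\textit{i})] for each $x\in E$ the path $t\mapsto w_t(x)$ is continuous
and tends to $1$;
\item[(\textit{ii})] $T_\nu w_t\leq1/4$ on $\{w_t<1\}$, for each $t\in\R_+$.
\end{enumerate}
Borel subsets of an exhaustible set are exhaustible. If $m\in ba(\B)_+$ is
carried by $E$ and $h$ is a bounded Borel function on $X\times\R_+$, put
\begin{equation}
\label{Doleans}
\bar m(h)=m\left(\set{E}\int_0^\infty h_t\,dw_t\right)
\end{equation}
The inner integral is taken path by path and is Borel on $E$, by a monotone
class argument. We have $\bar m(B\times]t,\infty[)=m(\set{B}(1-w_t))$, so that
$\bar m$ plays the role of a Dol\'eans-Dade measure for the finitely additive
supermartingale on the right hand side. Formula (\ref{Doleans}) is that of
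\cite[Section 5]{cassese}, with $m$ in place of a countably additive
probability.

\begin{lemma}
\label{lemma parts}
Let $E$ be exhaustible, with step law $\nu$. There are Borel functions
$I_g:X\to[0,1]$, $g\in\Gamma$, such that
\begin{equation}
\label{parts}
I_g+I_{g^{-1}}\circ g=\set{E\cap g^{-1}E}\qquad\text{and}\qquad
\sum_g\nu(g)I_g\leq\tfrac14\set{E}
\end{equation}
If $m\in ba(\B)_+$ is invariant and carried by $E$, then $m=0$.
\end{lemma}

\begin{proof}
The function $(x,t)\mapsto\set{E}(x)w_t(x)$ is Borel in $x$ and continuous in
$t$, hence jointly Borel. Define
$$
I_g(x)=\int_0^\infty w_t(gx)\,dw_t(x)\qquad x\in E\cap g^{-1}E
$$
and $I_g=0$ elsewhere. If $x$ and $gx$ are in $E$, both paths are continuous
and run from $0$ to $1$, so integration by parts gives
$I_g(x)+I_{g^{-1}}(gx)=1$. Otherwise both terms vanish. For $x\in E$ the
measure $dw_t(x)$ does not charge $\{t:w_t(x)=1\}$, by continuity. Thus
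(\textit{ii}) yields
$$
\sum_g\nu(g)I_g(x)\leq\int_0^\infty T_\nu w_t(x)\,dw_t(x)\leq\tfrac14
$$
and (\ref{parts}) is proved. If $m$ is invariant and carried by $E$, it is
carried by $E\cap g^{-1}E$ and therefore $m(I_g)+m(I_{g^{-1}})=m(X)$. By the
symmetry of $\nu$,
$$
\tfrac12m(X)=\sum_g\nu(g)m(I_g)=\bar m\big(T_\nu(\set{E}w)\big)\leq\tfrac14m(X)
$$
so that $m=0$.
\end{proof}

The last computation is a form of the mass transport principle
\cite{haggstrom}. All limits in it are taken along a single path, before $m$ is
applied, and this is why finite additivity is enough. The continuity in
(\textit{i}) is essential: the process that jumps from $0$ to $1$ everywhere at
time $1$ satisfies (\textit{ii}).

\section{A Uniqueness Criterion}
\label{sec criterion}

Uniqueness among the measures that vanish on null sets is governed by the
spectral gap, see Rosenblatt \cite{rosenblatt}. A spectral gap gives no
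information at an individual point, and we shall work with a pointwise
hypothesis. In this section $\mu$ is an invariant, countably additive
probability on $\B$, $\nu$ is a step law, $T=T_\nu$, and $\norm{\cdot}_2$ is
the norm of $L^2(\mu)$.

\begin{assumption}
\label{Ass}
There are $0<\rho<1$ and a $\mu$ integrable Borel function $H:X\to[1,\infty]$
such that, for every Lipschitz function $f$,
\begin{equation}
\label{mixing}
\abs{T^nf(x)-\mu(f)}\leq\rho^nH(x)\norm{f}\qquad n\geq0,\ x\in\{H<\infty\}
\end{equation}
\end{assumption}

This contains a spectral gap. Indeed $T$ is self adjoint on $L^2(\mu)$. If $f$
is Lipschitz, $\mu(f)=0$ and $\norm{f}_2=1$, then Jensen's inequality for the
spectral measure of $f$ gives
$\norm{Tf}_2^{2n}\leq\mu(fT^{2n}f)\leq\rho^{2n}\mu(H)\norm{f}^2$. Taking roots,
letting $n\to\infty$ and using the density of Lipschitz functions, we obtain
\begin{equation}
\label{gap}
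\norm{Tf}_2\leq\rho\norm{f}_2\qquad f\in L^2(\mu),\ \mu(f)=0
\end{equation}

\begin{proposition}
\label{proposition small}
Under Assumption \ref{Ass} there is $\eta>0$ such that $Y\cap\{H<\infty\}$ is
exhaustible whenever $Y\in\B$ and $\mu(Y)<\eta$.
\end{proposition}

\begin{proof}
Let $\Lambda\geq1$ bound the Lipschitz constants of the maps in the support of
$\nu$. Choose first an integer $b\geq1$ with $\Lambda\rho^{b-1}\leq1$, and then
an integer $\ell$ so large that
\begin{equation}
\label{epsilon}
\epsilon\equiv\rho^\ell\leq\frac{1}{32\cdot8^b}
\end{equation}
Put $P=T^\ell$ and $\eta=\epsilon^2/2$. Then
$\Lip(Pf)\leq\Lambda^\ell\Lip f\leq\epsilon^{1-b}\Lip f$. Moreover, by
(\ref{gap}) and the Cauchy Schwarz inequality,
\begin{equation}
\label{small support}
\mu(f\neq0)\leq\epsilon^2\quad\text{implies}\quad
\norm{Pf}_2\leq\abs{\mu(f)}+\epsilon\norm{f}_2\leq2\epsilon\norm{f}_2
\end{equation}

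Let $U\supset Y$ be open with $\mu(U)<\eta$; in particular $U\neq X$. Put
$$
v_t(x)=1\wedge\big(t\dist(x,X\setminus U)\big)\qquad\text{and}\qquad
\Phi(s)=1\wedge(8s-1)^+
$$
The function $\Phi$ is non decreasing and $8$-Lipschitz. It equals $0$ for
$s\leq1/8$ and $1$ for $s\geq1/4$. Define recursively
\begin{equation}
\label{iteration}
w^0_t=0,\qquad w^{n+1}_t=v_t\vee\Phi(Pw^n_t)
\end{equation}
By induction, $w^n_t(x)$ lies in $[0,1]$, is continuous in $(x,t)$, vanishes
for $t=0$ and is non decreasing both in $t$ and in $n$. Hence
$w_t=\lim_nw^n_t$ is an increasing process and, $P$ being a finite sum,
$w_t=v_t\vee\Phi(Pw_t)$ everywhere. It follows that $Pw_t<1/4$ on $\{w_t<1\}$,
which is (\textit{ii}) for the step law $\nu^{*\ell}$, and that $w_t\to1$ on
$U$. It remains to prove that the path of $w$ at $x$ is continuous if
$H(x)<\infty$.

Fix $t$, omit it from the notation and let $z^n=w^{n+1}-w^n$. From
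(\ref{iteration}),
\begin{equation}
\label{domination}
0\leq z^{n+1}\leq8Pz^n
\end{equation}
We bound $z^k$ first in mean and then in Lipschitz norm.

We claim that $\mu(w^n>0)\leq\epsilon^2$ for all $n$. This is clear for $n=0$.
If it holds for $n$, then $\norm{w^n}_2\leq\epsilon$ and
$\norm{Pw^n}_2\leq2\epsilon^2$ by (\ref{small support}), so that
$$
\mu(w^{n+1}>0)\leq\mu(U)+\mu(Pw^n>1/8)\leq\epsilon^2/2+256\epsilon^4\leq\epsilon^2
$$
Since $0\leq z^n\leq w^{n+1}$, we may apply (\ref{small support}) to $z^n$.
With (\ref{domination}) this gives
$\norm{z^{n+1}}_2\leq16\epsilon\norm{z^n}_2$ and thus
\begin{equation}
\label{mean}
\mu(z^k)\leq(16\epsilon)^k
\end{equation}
On the other hand $\Lip w^{n+1}\leq t\vee(8\epsilon^{1-b}\Lip w^n)$, whence
$\Lip w^{k+1}\leq t(8\epsilon^{1-b})^k$ and
\begin{equation}
\label{Lipschitz}
\norm{z^k}\leq(1+2t)(8\epsilon^{1-b})^k
\end{equation}

Given $n$, let $k=\lfloor n/(b+1)\rfloor$, so that $bk\leq n-k\leq bk+b$. We
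apply (\ref{domination}) $n-k$ times, then (\ref{mixing}) to the function $z^k$,
then (\ref{mean}), (\ref{Lipschitz}) and (\ref{epsilon}). If $H(x)<\infty$ the
result is
\begin{align*}
z^n(x)&\leq8^{n-k}P^{n-k}z^k(x)\\
&\leq8^{bk+b}\left(\mu(z^k)+\epsilon^{bk}H(x)\norm{z^k}\right)\\
&\leq8^{bk+b}\left((16\epsilon)^k+(1+2t)H(x)(8\epsilon)^k\right)\\
&\leq8^b(2+2t)H(x)\,2^{-k}
\end{align*}
The series $\sum_nz^n_t(x)$ of continuous functions of $t$ therefore converges
uniformly on bounded intervals. Its sum is $w_t(x)$.
\end{proof}

\begin{theorem}
\label{theorem criterion}
Under Assumption \ref{Ass}, every invariant $m\in ba(\B)_+$ which is carried by
$\{H<\infty\}$ is a multiple of $\mu$.
\end{theorem}

\begin{proof}
Both components of $m$ in Lemma \ref{lemma YH} are carried by $\{H<\infty\}$.
By that lemma and Proposition \ref{proposition small}, $m^\perp$ is carried by
an exhaustible set, so $m^\perp=0$ by Lemma \ref{lemma parts}. Thus $m$ is
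countably additive. For Lipschitz $f$, invariance, (\ref{mixing}) and bounded
convergence give $m(f)=\lim_nm(T^nf)=m(X)\mu(f)$. These functions determine a
countably additive measure on $\B$.
\end{proof}

The recursion (\ref{iteration}) is a smoothed form of a device from online
routing in expander graphs, where a vertex is dealt with in advance as soon as
too many of its neighbours are occupied; see \cite{arora} and \cite{girao}. The
difficulty here is that the group stretches distances, so that $w^n$ lives on
finer and finer scales and its convergence in mean says nothing at a given
point. We use the contraction in mean only during a fixed fraction of the
steps, and spend the remaining ones on equidistribution. Those cost a factor
$8$ each, which is affordable because the fraction $1/(b+1)$ does not depend on
$\ell$.

For rotations of the $d$-sphere with a spectral gap, Assumption \ref{Ass} holds
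with $H$ constant. Indeed $\norm{T^nf}\leq\norm{f}$, and
$\sup\abs{h}^{d+2}\leq C\norm{h}_2^2$ when $\norm{h}\leq1$. Theorem
\ref{theorem criterion} thus recovers the solution for the sphere, which is due
to Slutsky \cite{slutsky}.

\section{Invariant Measures on the Torus}
\label{sec torus}

Let now $X=\T^d$, $d\geq2$, with the quotient of the Euclidean metric and with
Lebesgue measure $\lambda$, and let $Q=\Q^d/\Z^d$. From here on $\Gamma$ is a
finitely generated subgroup of $\SL_d(\Z)$ which is \textit{strongly
irreducible} (it preserves no finite union of proper non zero subspaces of
$\R^d$) and \textit{proximal} (some element has a simple eigenvalue which
exceeds all others in modulus). The group $\SL_d(\Z)$ itself is an example. We
let $\nu$ be uniform on a finite symmetric generating set, $T=T_\nu$ and
$e_a(x)=e^{2\pi i\langle a,x\rangle}$.

Two known results are used. The first is Furstenberg's theorem
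\cite[Part A, Chapter III]{bougerol}: there is $\chi_1>0$ such that
\begin{equation}
\label{Furstenberg}
\lim_n\frac1n\sum_g\nu^{*n}(g)\log\abs{gy}=\chi_1
\qquad\text{uniformly in }y\in\R^d,\ \abs{y}=1
\end{equation}
The second is due to Bourgain, Furman, Lindenstrauss and Mozes
\cite[Theorem A]{bflm}.

\begin{lemma}
\label{lemma BFLM}
There are $\chi,C>0$ with the following property. Let $x\in\T^d$,
$a\in\Z^d\setminus\{0\}$ and $s>0$. If $\abs{T^ne_a(x)}>2s$ for some
$n>C\log(2\abs{a}/s)$, then there are a positive integer $q<(2\abs{a}/s)^C$ and
$r\in\T^d$ such that $qr=0$ and $\dist(x,r)<e^{-\chi n}$.
\end{lemma}

Exponential equidistribution fails on $Q$, and also at the uncountably many
points that are very well approximated by $Q$. We exhaust these by a second
increasing process, built from a drift function of the kind introduced by Eskin
and Margulis \cite{eskin}.

By (\ref{Furstenberg}) there is $j$ with $\sum_g\nu^{*j}(g)\log\abs{gy}\geq1$
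for all unit vectors $y$. The logarithms in this sum are bounded in modulus by
some $M$, and $e^{-s}\leq1-s+s^2$ for $\abs{s}\leq1$. For a small
$\beta\in]0,1[$ we thus have
$\sum_g\nu^{*j}(g)\abs{gy}^{-\beta}\leq1-\beta+\beta^2M^2<1$. By homogeneity
and iteration, some multiple $\ell$ of $j$ satisfies
\begin{equation}
\label{contraction}
\sum_g\nu^{*\ell}(g)\abs{gy}^{-\beta}\leq\tfrac18\abs{y}^{-\beta}
\qquad y\in\R^d\setminus\{0\}
\end{equation}
Define the following functions from $\T^d$ to $[0,\infty]$:
\begin{equation}
\label{F}
u(x)=\dist(x,0)^{-\beta},\qquad u_q(x)=\sum_{\{r:qr=0\}}u(x-r),\qquad
F=\sum_{q\geq1}q^{-d-2}u_q
\end{equation}
The set $\{r:qr=0\}$ has $q^d$ points and $\beta<d$, so $F$ is $\lambda$
integrable. Each $g\in\Gamma$ permutes that set, so that
\begin{equation}
\label{permute}
u_q(gx)=\sum_{\{r:qr=0\}}u(g(x-r))
\end{equation}
Since $u\circ g$ lies between two positive multiples of $u$, the set
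$\{F=\infty\}$ is invariant. It contains $Q$.

\begin{proposition}
\label{proposition Liouville}
The set $\{F=\infty\}\setminus Q$ is exhaustible.
\end{proposition}

\begin{proof}
Let $P=T^\ell$, with $\ell$ as in (\ref{contraction}), and let $\Lambda\geq1$
bound the operator norms of the matrices $g$ in the (symmetric) support of
$\nu^{*\ell}$. If $0<\dist(x,0)<1/(2\Lambda)$ and $y$ is the shortest lift of
$x$, then $\dist(gx,0)=\abs{gy}$ for these $g$, and $Pu(x)\leq u(x)/8$. If
$\dist(x,0)\geq1/(2\Lambda)$, then $\dist(gx,0)\geq1/(2\Lambda^2)$. Hence
$Pu\leq u/8+K$ everywhere, with $K=(2\Lambda^2)^\beta$. By (\ref{permute}),
$Pu_q\leq u_q/8+Kq^d$. With the convention $0\cdot\infty=0$, put
$$
F_t=\sum_{q\geq1}\big(1\wedge(t-q+1)^+\big)q^{-d-2}u_q\qquad\text{and}\qquad
w_t=1\wedge\frac{F_t}{16K}
$$
Then $w$ is an increasing process and $PF_t\leq F_t/8+2K$. On $\{w_t<1\}$ we
have $F_t<16K$ and so $Pw_t\leq PF_t/(16K)\leq1/4$. If $x\notin Q$, all the
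numbers $u_q(x)$ are finite, and only finitely many of them enter $F_t(x)$ on a
bounded time interval. The path of $w$ at $x$ is thus continuous, and it tends
to $1$ if $F(x)=\infty$.
\end{proof}

\begin{lemma}
\label{lemma mixing}
Assumption \ref{Ass} holds for $\mu=\lambda$, with $H$ a constant multiple of
$1+F$.
\end{lemma}

\begin{proof}
Choose $\kappa>0$ such that $2C\kappa<1$ and $(2C(d+2)+1)\kappa<\beta\chi$, and
put $R=e^{\kappa n}$. For all $n$ larger than some $n_0$,
$$
n>C\log(2R^2)\qquad\text{and}\qquad(2R^2)^{-C(d+2)}e^{\beta\chi n}\geq R
$$
Let $n>n_0$ and $0<\abs{a}\leq R$. If $\abs{T^ne_a(x)}>2/R$, then Lemma
\ref{lemma BFLM} with $s=1/R$ provides $q<(2R^2)^C$ such that
$F(x)\geq q^{-d-2}e^{\beta\chi n}\geq R$. As $\abs{T^ne_a}\leq1$, in either case
\begin{equation}
\label{Fourier}
\abs{T^ne_a(x)}\leq\frac{2+F(x)}{R}
\end{equation}
Let $N=\lfloor R^{1/(2d)}\rfloor$ and enlarge $n_0$ so that $N\sqrt d\leq R$.
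Given a Lipschitz function $f$, let $f_N$ be its convolution with the product
Fej\'er kernel of order $N$. This is a trigonometric polynomial with constant
term $\lambda(f)$. It has at most $(2N)^d$ frequencies, all of length at most
$R$, and its coefficients are bounded by $\norm{f}$. Moreover
$\sup\abs{f-f_N}\leq C_dN^{-1/2}\norm{f}$, with $C_d$ depending only on $d$. By
(\ref{Fourier}),
$$
\abs{T^nf(x)-\lambda(f)}\leq\left(C_dN^{-1/2}+2^dR^{-1/2}(2+F(x))\right)\norm{f}
$$
This is (\ref{mixing}) for $n>n_0$, with $\rho=e^{-\kappa/(4d)}$ and $H$ a large
multiple of $1+F$. The left hand side never exceeds $2\norm{f}$, so a larger
multiple covers $n\leq n_0$ as well.
\end{proof}

\begin{theorem}
\label{theorem torus}
Let $\Gamma\subset\SL_d(\Z)$, $d\geq2$, be finitely generated, strongly
irreducible and proximal. If $m$ is a finite, positive, finitely additive and
$\Gamma$ invariant measure on the Borel sets of $\T^d$, then
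\begin{equation}
\label{rigidity}
m(B)=m(\T^d\setminus Q)\,\lambda(B)+m(B\cap Q)\qquad B\in\B
\end{equation}
In particular, $\lambda$ is the only finitely additive invariant probability on
$\B$ that vanishes on $Q$.
\end{theorem}

\begin{proof}
The sets $Q$, $\{F=\infty\}\setminus Q$ and $\{F<\infty\}$ are invariant and
partition $\T^d$, so the restriction of $m$ to each of them is invariant. The
second restriction is zero, by Proposition \ref{proposition Liouville} and Lemma
\ref{lemma parts}. The third is a multiple of $\lambda$, by Lemma
\ref{lemma mixing} and Theorem \ref{theorem criterion}.
\end{proof}

For countably additive $m$ the conclusion is contained in \cite{bflm}. It passes
of course to any larger group. Every non amenable subgroup of $\SL_2(\Z)$
contains a free group of rank two, which is strongly irreducible and proximal,
so all these subgroups are covered.

For measures on the Lebesgue sets, Dani \cite{dani} needs only that the group be
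irreducible and non amenable. On Borel sets that is not enough. The subgroup of
$\SL_4(\Z)$ generated by $\SL_2(\Z)\times\SL_2(\Z)$ and the exchange of the two
factors has both properties. Yet it preserves the average of the Haar measures
of $\T^2\times\{0\}$ and $\{0\}\times\T^2$, which vanishes on $Q$.

\section{The Borel Ruziewicz Problem in the Affine Plane}
\label{sec plane}

Let $\Gamma$ be as in Theorem \ref{theorem torus}. If $V$ is a $\Gamma$
invariant subgroup of $\R^d$, we write $\Gamma\ltimes V$ for the group of the
maps $x\mapsto gx+v$ with $g\in\Gamma$ and $v\in V$. By a \textit{content} we
mean a finitely additive function from the bounded Borel subsets of $\R^d$ to
$\R_+$. Let $\pi:\R^d\to\T^d$ be the projection.

\begin{theorem}
\label{theorem plane}
Let $V$ be a $\Gamma$ invariant subgroup of $\R^d$ containing $\Z^d$. The
following are equivalent:
\begin{enumerate}
\item[(\textit{i})] every $\Gamma\ltimes V$ invariant content is a multiple of
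Lebesgue measure;
\item[(\textit{ii})] $V\not\subset\Q^d$.
\end{enumerate}
In particular, every content in the plane which is invariant under
$\SL_2(\Z)\ltimes\R^2$ is a multiple of area.
\end{theorem}

\begin{proof}
Assume (\textit{ii}) and let $m$ be an invariant content. Define
$\hat m\in ba(\B)_+$ by $\hat m(B)=m(\pi^{-1}B\cap[0,1[^d)$. If $\pi$ is
injective on a bounded Borel set $A$, then $m(A)=\hat m(\pi A)$, as one sees by
cutting $A$ along the integer grid. Each map in $\Gamma\ltimes V$ descends to a
bijection of $\T^d$ and preserves this class of sets, so it preserves $\hat m$.
If $v\in V\setminus\Q^d$, the sets $Q+k\pi(v)$, $k\in\Z$, are pairwise disjoint
and have the same measure. Therefore $\hat m(Q)=0$, and $\hat m$ is a multiple
of $\lambda$ by Theorem \ref{theorem torus}. Cutting along the grid once more
gives (\textit{i}).

If $V\subset\Q^d$, let $m(A)$ be the limit of
$(n!)^{-d}\#\big(A\cap(n!)^{-1}\Z^d\big)$ along a free ultrafilter. Each map in
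$\Gamma\ltimes V$ preserves the lattice $(n!)^{-1}\Z^d$ for $n$ large, so $m$ is
an invariant content. It gives mass $1$ to $\Q^d\cap[0,1[^d$.
\end{proof}

This answers the question of \cite{gmp} for von Neumann's action. The functions
in (\ref{parts}) contain more information, since they describe a transport of
mass. We turn it into an injection by rounding over large tiles, an idea which
we take from Marks and Unger \cite{marks}. If $G$ is a group of transformations,
a \textit{piecewise $G$ map} is a map whose domain is a finite union of Borel
sets, on each of which it agrees with an element of $G$. Fix an irrational
number $\alpha$ and let $G_0=\Gamma\ltimes(\Z^d+\alpha\Z^d)$. This countable
group acts both on $\R^d$ and on $\T^d$.

\begin{lemma}
\label{lemma injection}
If $N\subset\T^d$ is a Borel null set and $D\subset\T^d$ is open and non empty,
there is a piecewise $G_0$ injection of $N$ into $D$. The same is true in $\R^d$
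if $N$ is bounded.
\end{lemma}

\begin{proof}
For bounded Borel functions $f,h\geq0$ on $\T^d$, write $f\preceq h$ if there
are finitely many Borel functions $f_i\geq0$ and elements $g_i\in G_0$ such that
\begin{equation}
\label{transport}
f=\sum_if_i\qquad\text{and}\qquad\sum_if_i\circ g_i^{-1}\leq h
\end{equation}
This relation is compatible with sums and with positive multiples. It is also
transitive: if $(h_j,g'_j)$ witness $h\preceq h'$, then the functions
$f_i\cdot((h_j/h)\circ g_i)$, with $0/0=0$, and the elements $g'_jg_i$ witness
$f\preceq h'$.

We first show that $\set{N}\preceq\epsilon$ for every constant $\epsilon>0$. If
$E$ is exhaustible with step law $\sigma$ and is $\Gamma$ invariant, then by
(\ref{parts})
$$
\set{E}=\sum_g\sigma(g)I_g+\sum_g\sigma(g)I_{g^{-1}}\circ g
\preceq2\sum_g\sigma(g)I_g\leq\tfrac12\set{E}
$$
so that $\set{E}\preceq2^{-k}$ for all $k$. If $N$ is disjoint from $Q$, then so
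is the null set $\Gamma N$. Its intersections with $\{F<\infty\}$ and
$\{F=\infty\}$ are invariant, and they are exhaustible by Propositions
\ref{proposition small} and \ref{proposition Liouville}. This proves the claim
for such $N$. In general it applies to $N\setminus Q$ and to the translate of
$N\cap Q$ by $(\alpha,0,\ldots,0)$, and hence to $N$.

The group $\Z^d$ acts freely on $\T^d$ by $x\mapsto x+\alpha v$. We give each
orbit the metric which comes from the maximum norm of $\Z^d$, and call its balls
boxes. The orbits are dense, so finitely many translates of $D$ under this
action cover $\T^d$. Every box of a certain fixed radius therefore meets $D$.
Consequently there is $c>0$ such that, for all large $L$, every box of radius
$L/2$ contains at least $cL^d$ points of $D$. Put $\epsilon=3^{-d}c/2$ and fix
$(f_i,g_i)$ as in (\ref{transport}) for $f=\set{N}$ and $h=\epsilon$.

Let $L$ be a large integer. Choose a Borel set of centres which is maximal with
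the property that distinct centres in one orbit are at distance greater than
$L$. (Partition $\T^d$ into finitely many Borel sets so small that each has this
property, and add their points greedily, one set at a time.) Attach each point
to a nearest centre in its orbit, breaking ties by a Borel linear order of
$\T^d$. This partitions $\T^d$ into finite tiles. Each tile contains the box of
radius $L/2$ about its centre and is contained in that of radius $L$. For two
tiles $S,S'$ put
$$
\varphi(S,S')=\sum_i\ \sum_{x\in S\cap g_i^{-1}S'}f_i(x)
$$
By (\ref{transport}),
\begin{equation}
\label{tiles}
\sum_{S'}\varphi(S,S')=\#(S\cap N)\qquad\text{and}\qquad
\sum_S\varphi(S,S')\leq\epsilon(2L+1)^d\leq\tfrac12cL^d
\end{equation}
The linear parts of the maps $g_i^{-1}$ are integer matrices. Hence each set
$g_i^{-1}S'$ lies in a single box of radius $ML$, with $M$ independent of $L$
and $S'$. The centres of the tiles that meet this box lie in a box of radius
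$(M+1)L$ and are more than $L$ apart. The number of tiles $S$ with
$\varphi(S,S')>0$ is thus at most some $K$ independent of $L$ and $S'$. We take
$L$ so large that $K\leq cL^d/2$.

By the first part of (\ref{tiles}), the points of $S\cap N$ can be distributed
among the tiles so that at most $\lceil\varphi(S,S')\rceil$ of them go to $S'$.
By the second part, $S'$ receives at most $cL^d/2+K\leq\#(S'\cap D)$ points in
all, and we assign them to distinct points of $S'\cap D$. Each choice is among
finitely many possibilities and is made Borel by taking the first in the
lexicographic order induced by our linear order. We have obtained a Borel
injection of $N$ into $D$. It moves each point by a map $\tau g_i\tau'$, where
$\tau$ and $\tau'$ are translations by vectors $\alpha v$ with $v\in\Z^d$ of
maximum norm at most $2L$. These maps are finite in number.

In $\R^d$, cut $N$ along the integer grid into finitely many sets $N_j$ and
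choose disjoint open balls $D_j\subset D$ of diameter less than $1$. The
injection of $\pi N_j$ into $\pi D_j$ lifts to one of $N_j$ into $D_j$. As both
sets are bounded, the lift involves only finitely many integer translations.
\end{proof}

\begin{theorem}
\label{theorem equidecomposition}
Let $A,B\subset\R^2$ be bounded Borel sets with non empty interior and let
$G=\SL_2(\Z)\ltimes\R^2$. There are a partition of $A$ into Borel sets
$A_1,\ldots,A_n$ and $g_1,\ldots,g_n\in G$ such that $g_1A_1,\ldots,g_nA_n$
partition $B$ if and only if $A$ and $B$ have the same area.
\end{theorem}

\begin{proof}
The condition is clearly necessary. If it holds, then by
\cite[Corollary 1.10(i) and Theorem 1.11]{gmp} there are Borel null sets
$N_1\subset A$, $N_2\subset B$ and a piecewise $G$ bijection
$\psi:A\setminus N_1\to B\setminus N_2$. Take $\Gamma=\SL_2(\Z)$ and let $G_1$
be the countable group generated by $G_0$ and the maps that occur in $\psi$. The
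set $N=G_1(N_1\cup N_2)$ is Borel, null and $G_1$ invariant, so $\psi$ maps
$A\setminus N$ onto $B\setminus N$.

By Lemma \ref{lemma injection} there is a piecewise $G_0$ injection of $A\cap N$
into the interior of $B$. Its range lies in $B\cap N$, because $N$ is invariant.
In the same way $B\cap N$ injects into $A\cap N$. The Schr\"oder Bernstein
construction gives a bijection of $A\cap N$ onto $B\cap N$ which agrees with the
first injection on a Borel set and with the inverse of the second on the rest.
Together with $\psi$ it forms a piecewise $G$ bijection of $A$ onto $B$.
\end{proof}

With Lebesgue measurable pieces this is \cite[Corollary 1.12]{gmp}. Borel pieces
were obtained in \cite{marks}, using translations only, when both boundaries
have upper Minkowski dimension less than $2$. Theorem
\ref{theorem equidecomposition} requires nothing of the boundaries. It is false
for isometries of the plane, even with arbitrary pieces, by examples of
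Laczkovich; see \cite[Section 1.1]{gmp}.

\begin{thebibliography}{99}

\bibitem{arora} S. Arora, F. T. Leighton and B. M. Maggs, \textit{On-line
algorithms for path selection in a nonblocking network}, SIAM J. Comput.
\textbf{25} (1996), 600--625.

\bibitem{banach} S. Banach, \textit{Sur le probl\`eme de la mesure}, Fund. Math.
\textbf{4} (1923), 7--33.

\bibitem{bougerol} P. Bougerol and J. Lacroix, \textit{Products of Random
Matrices with Applications to Schr\"odinger Operators}, Birkh\"auser, Boston,
1985.

\bibitem{bflm} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes,
\textit{Stationary measures and equidistribution for orbits of nonabelian
semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011), 231--280.

\bibitem{cassese} G. Cassese, \textit{Finitely additive supermartingales},
J. Theoret. Probab. \textbf{21} (2008), 586--603.

\bibitem{cjmst} C. Conley, S. Jackson, A. Marks, B. Seward and R. Tucker-Drob,
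\textit{Hyperfiniteness and Borel combinatorics}, J. Eur. Math. Soc.
\textbf{22} (2020), 877--892.

\bibitem{dani} S. G. Dani, \textit{On invariant finitely additive measures for
automorphism groups acting on tori}, Trans. Amer. Math. Soc. \textbf{287}
(1985), 189--199.

\bibitem{drinfeld} V. G. Drinfeld, \textit{Finitely additive measures on $S^2$
and $S^3$, invariant with respect to rotations}, Funct. Anal. Appl. \textbf{18}
(1984), 245--246.

\bibitem{eskin} A. Eskin and G. A. Margulis, \textit{Recurrence properties of
random walks on finite volume homogeneous manifolds}, in: Random Walks and
Geometry, de Gruyter, Berlin, 2004, 431--444.

\bibitem{girao} A. Gir\~ao and E. Hurley, \textit{Embedding induced trees in
sparse expanding graphs}, arXiv:2406.04260.

\bibitem{gmp} \L. Grabowski, A. M\'ath\'e and O. Pikhurko, \textit{Measurable
equidecompositions for group actions with an expansion property}, J. Eur. Math.
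Soc. \textbf{24} (2022), 4277--4326. Numbering as in arXiv:1601.02958.

\bibitem{haggstrom} O. H\"aggstr\"om, \textit{Infinite clusters in dependent
automorphism invariant percolation on trees}, Ann. Probab. \textbf{25} (1997),
1423--1436.

\bibitem{margulis80} G. A. Margulis, \textit{Some remarks on invariant means},
Monatsh. Math. \textbf{90} (1980), 233--235.

\bibitem{margulis82} G. A. Margulis, \textit{Finitely-additive invariant
measures on Euclidean spaces}, Ergodic Theory Dynam. Systems \textbf{2} (1982),
383--396.

\bibitem{marks} A. Marks and S. Unger, \textit{Borel circle squaring}, Ann. of
Math. \textbf{186} (2017), 581--605.

\bibitem{neumann} J. von Neumann, \textit{Zur allgemeinen Theorie des Masses},
Fund. Math. \textbf{13} (1929), 73--116.

\bibitem{rosenblatt} J. Rosenblatt, \textit{Uniqueness of invariant means for
measure-preserving transformations}, Trans. Amer. Math. Soc. \textbf{265}
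(1981), 623--636.

\bibitem{slutsky} K. Slutsky, \textit{The Borel Ruziewicz problem},
arXiv:2611.24066.

\bibitem{sullivan} D. Sullivan, \textit{For $n>3$ there is only one finitely
additive rotationally invariant measure on the $n$-sphere defined on all
Lebesgue measurable subsets}, Bull. Amer. Math. Soc. \textbf{4} (1981),
121--123.

\bibitem{wagon} G. Tomkowicz and S. Wagon, \textit{The Banach--Tarski Paradox},
2nd ed., Cambridge University Press, 2016.

\bibitem{yosida} K. Yosida and E. Hewitt, \textit{Finitely additive measures},
Trans. Amer. Math. Soc. \textbf{72} (1952), 46--66.

\end{thebibliography}

\end{document}
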